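\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{The FBSDE approach to the Kosterlitz--Thouless transition of the Ohmic spin--boson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for small tunnelling amplitude the localisation transition of the Ohmic spin--boson model, or equivalently of the continuous inverse-square Ising chain, is of Kosterlitz--Thouless type. The jump of the magnetisation satisfies the universal relation $\alpha_c m^2=1$, the susceptibility has an essential singularity $\log\chi\asymp(\alpha_c-\alpha)^{-1/2}$, and the magnetisation has a square-root cusp. We also compute the exponential order of the Kondo scale. The proof describes the measure by a forward-backward system in which pairs of spin flips are inserted scale by scale. The effective force is compared with an explicit approximation, and the remainder is controlled by a backward equation, uniformly in the configuration.
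\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the critical behaviour of a two-level system coupled to an Ohmic bath. The Hamiltonian is formally
\[
H=-\tfrac{\Delta}{2}\sigma^x+\sum_j\omega_ja_j^*a_j+\tfrac12\sigma^z\sum_jc_j(a_j+a_j^*),
\qquad \sum_jc_j^2\delta(\omega-\omega_j)=2\alpha\omega e^{-\omega},
\]
with tunnelling amplitude $\Delta>0$ and coupling $\alpha>0$. Integrating out the bath at zero temperature leaves a measure on spin paths $\sigma:\R\to\{\pm1\}$, see \cite{Leggett,SD}:
\begin{equation}\label{eq:mu}
\mu_\Lambda(\dd\sigma)\propto(\Delta/2)^{N(\sigma)}e^{-\alpha\En(\sigma)}\,\dd\sigma,
\qquad
\En(\sigma)=\frac14\iint\frac{1-\sigma(p)\sigma(q)}{(1+|p-q|)^2}\,\dd p\,\dd q .
\end{equation}
Here $\sigma=1$ near $\pm\infty$, the $N(\sigma)$ jumps of $\sigma$ (its \emph{kinks}) lie in a bounded set $\Lambda$, and $\dd\sigma$ is Lebesgue measure on their ordered positions. This is an Ising chain with inverse-square interaction, and it is also the kink gas which Anderson, Yuval and Hamann \cite{AYH} associated with the Kondo problem. Let $\langle\cdot\rangle$ be the limit of $\mu_{[-L,L]}$ as $L\to\infty$, and put
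\[
m(\alpha)=\langle\sigma(0)\rangle,\qquad
\chi(\alpha)=\int_\R\langle\sigma(0)\sigma(p)\rangle\,\dd p,\qquad
\alpha_c=\inf\{\alpha:m(\alpha)>0\}.
\]

According to \cite{AYH,Kosterlitz}, near $(\alpha,\Delta)=(1,0)$ the effective values $1+\xi$ and $\eta$ of $\alpha$ and $\Delta$ at length $e^l$ should follow the equations
\begin{equation}\label{eq:KT}
\xi'=-\eta^2,\qquad \eta'=-\xi\eta .
\end{equation}
This prediction has been the basis for the physics of the model for more than fifty years. We prove it with error terms, and we derive its consequences for $m$ and $\chi$.

Our method adapts the idea of Gubinelli and Meyer \cite{GM}. They realise the sine-Gordon measure as the terminal law of a dynamics along the scales, driven by an effective force. They solve the flow equation for this force only approximately. The remainder is determined by a backward equation along the dynamics, which makes the whole a forward-backward stochastic differential equation (FBSDE), and it is estimated uniformly in the field.

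Here the forward dynamics is a jump process. At scale $t$ it flips an interval of length $t$, which we call a \emph{dipole}, at rate $e^{-F_t}$. The \emph{force} $F_t$ is the change of an effective potential $W_t$ under the flip. Since the model is marginal, an error in $F_t$ made at a small scale never dies out. We therefore approximate the \emph{second} differences of $W_t$, in which the tunnelling amplitude does not appear:
\begin{equation}\label{eq:ansatz}
\delta_a\delta_bW_t=\alpha M_t^2\,\delta_a\delta_b\En+\text{remainder}.
\end{equation}
In this formula $\delta_a$ is the change under flipping an interval $a$, and $M_t$ is an exactly defined running magnetisation. The backward equation shows that the remainder is dominated by the current scale. An algebraic identity then recovers the force from \eqref{eq:ansatz}.

\begin{theorem}\label{thm:main}
There is $\Delta_0>0$ such that for each $0<\Delta\leqslant\Delta_0$ we have $\alpha_c=1+\Delta+O(\Delta^2)$, $\chi(\alpha)<\infty$ for $\alpha<\alpha_c$, and the following statements hold.
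\begin{enumerate}[a)]
\item \textbf{\textup{(Universal jump)}} $\alpha_c\,m(\alpha_c)^2=1$. Moreover, at $\alpha=\alpha_c$,
\[
\Big\langle\Big(\frac1t\int_0^t\sigma\Big)^2\Big\rangle=m(\alpha_c)^2\Big(1+\frac{1+o(1)}{\log t}\Big),\qquad t\to\infty .
\]
\item \textbf{\textup{(Essential singularity)}} As $\alpha\uparrow\alpha_c$,
\[
\log\chi(\alpha)=\frac{\pi+O(\sqrt\Delta)}{\sqrt{2\Delta(\alpha_c-\alpha)}} .
\]
\item \textbf{\textup{(Square-root cusp)}} As $\alpha\downarrow\alpha_c$,
\[
\alpha\,m(\alpha)^2-1=\big(1+O(\sqrt\Delta)\big)\sqrt{2\Delta(\alpha-\alpha_c)} .
\]
\end{enumerate}
The implicit constants are absolute. Statements b) and c) hold on a neighbourhood of $\alpha_c$ which may depend on $\Delta$.
\end{theorem}

The same analysis gives the Kondo scale $1/\chi$ to exponential order.

\begin{theorem}\label{thm:kondo}
Let $\gamma<1$ and $\alpha=1+\gamma\Delta$. Then
\[
\lim_{\Delta\to0}\Delta\log\chi=T(\gamma):=
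\begin{cases}
\arccos(-\gamma)/\sqrt{1-\gamma^2},&|\gamma|<1,\\
1,&\gamma=-1,\\
\operatorname{arccosh}(-\gamma)/\sqrt{\gamma^2-1},&\gamma<-1.
\end{cases}
\]
\end{theorem}

In the usual dictionary \cite{Leggett}, $\gamma=-1$ is the isotropic antiferromagnetic Kondo model and $\Delta=\rho J$. Theorem~\ref{thm:kondo} then reads $1/\chi=\exp(-(1+o(1))/\rho J)$, which is the Kondo temperature.

\begin{remark}
Our results concern the measure \eqref{eq:mu} with $\Delta$ small. We do not treat large $\Delta$, the lattice chain, or the fermionic Kondo Hamiltonian. In b) and c) we determine the exponent exactly, but the amplitude only up to a factor $1+O(\sqrt\Delta)$.
\end{remark}

\subsection{Related work}

Thouless \cite{Thouless} argued that the magnetisation of the inverse-square chain cannot vanish continuously. The scaling equations are due to Anderson, Yuval and Hamann \cite{AYH}, and the critical behaviour was worked out from them by Kosterlitz \cite{Kosterlitz}. We refer to \cite{Leggett} for their role in the spin--boson problem.

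On the rigorous side, Fr\"ohlich and Spencer \cite{FS} proved that the lattice chain has a phase transition. Aizenman, Chayes, Chayes and Newman \cite{ACCN}, building on \cite{AN}, proved the discontinuity, in the form of the inequality which here reads $\alpha_cm(\alpha_c)^2\geqslant1$. Imbrie and Newman \cite{IN} showed that the critical coupling tends to $1$ when kinks become rare. Short proofs of the transition and of the discontinuity were given in \cite{DGT}. The spin--boson model itself is treated in \cite{SD,Spohn}, and more recently in \cite{BHKP}. To our knowledge, none of the following was known for this model or for the lattice chain: equality in the Thouless bound, the rate of divergence of $\chi$, the cusp of $m$, or the slope of the critical line.

Rigorous renormalisation group results exist for related marginal models. Falco \cite{Falco} constructed the Kosterlitz--Thouless line of the two-dimensional Coulomb gas at small activity, and Benfatto, Gallavotti and Jauslin \cite{BGJ} analysed a hierarchical Kondo model. The FBSDE analysis of sine-Gordon in \cite{GM}, continued in \cite{Meyer}, concerns the subcritical regime.

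Several ingredients of our proof come from elsewhere. Eliminating the closest pair of kinks is the procedure of \cite{AYH}, which we keep exact. Working with second derivatives of the effective potential is familiar from the Polchinski equation, see \cite{BB}. The passage from a cut at every scale to a power-law decay follows the strategy of \cite{AN}.

\subsection{Notation and assumptions}\label{sec:notation}

\begin{itemize}
\item The set $\Lambda$ is a finite union of bounded intervals, $\vac$ is the configuration without kinks, and $k(p)=(1+|p|)^{-2}$. The constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, are absolute. We assume that $|\alpha-1|\leqslant1/20$ and that $\Delta$ is small.

\item For an interval $a=[u,v]$, let $\sigma^a$ be $\sigma$ flipped on $a$, and let $\delta_aG(\sigma)=G(\sigma^a)-G(\sigma)$. We put
\[
\Phi_a(p)=\frac{|a|}{|p-u|\,|p-v|},\qquad \Phi_a^s=\min(\Phi_a,1/s).
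\]
Then $\int\Phi_a^s\lesssim\log(4|a|/s)$ for $|a|\geqslant s/2$.

\item We have $\delta_a\En(\sigma)=\int_a\int_{a^c}\sigma(p)\sigma(q)k(p-q)$, and in particular $\delta_a\En(\vac)=2\log(1+|a|)$. Given a second interval $b$, set $B=a$ if $a\cap b=\emptyset$ and $B=a^c$ if $b\subset a$. Then
\begin{equation}\label{eq:bare}
\delta_a\delta_b\En(\sigma)=-2\int_b\int_B\sigma(p)\sigma(q)k(p-q),\qquad
|\delta_a\delta_b\En|\leqslant2\Phi(a,b),
\end{equation}
where $\Phi(a,b):=\int_b\int_B(p-q)^{-2}=\int_b\Phi_a$. The case $a\subset b$ is covered by symmetry.

\item The \emph{obstacles} of $(\Lambda,\sigma)$ are the kinks of $\sigma$ and the points of $\Lambda^c$. An interval, or a disjoint or nested pair of intervals, is \emph{$t$-free} if all its endpoints are at distance at least $t/2$ from each other and from the obstacles.
\end{itemize}

We also use some standard facts. The measure $\mu_\Lambda$ is the limit as $h\to0$ of Ising ferromagnets on $h\mathbb Z$, see \cite{SD,Spohn}. Their couplings are $J_{pq}=\frac\alpha2h^2k(p-q)$, together with a nearest-neighbour term given by $e^{-2J}=h\Delta/2$ in $\Lambda$ and by $J=\infty$ outside $\Lambda$. By the Griffiths inequalities, correlations increase with $\alpha$ and decrease with $\Lambda$. The state $\langle\cdot\rangle$ is translation invariant and mixing, and it agrees with the free state if $m=0$.

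For the lattice models we use the random-cluster representation and its comparison between boundary conditions \cite{Grimmett}. We also use the Simon--Lieb inequality in the following form \cite{DT}. For a finite ferromagnet without field, a set $S\ni0$ and $z\notin S$,
\begin{equation}\label{eq:SL}
\langle\sigma_0\sigma_z\rangle\leqslant\sum_{p\in S,\,q\notin S}\tanh(J_{pq})\langle\sigma_0\sigma_p\rangle^{\mathrm{free}}_S\langle\sigma_q\sigma_z\rangle .
\end{equation}

\section{Forward-backward set-up for the kink gas}

In this section we decompose $\mu_\Lambda$ along the scales and derive the exact equations used in the rest of the paper.

\subsection{Scale decomposition}

A \emph{gap} is an interval between two consecutive kinks. Let $\Omega_t$ be the set of configurations with kinks in $\Lambda$ all of whose gaps $g$ satisfy
\begin{equation}\label{eq:hardcore}
|g|\geqslant\min\big(t,\dist(g,\Lambda^c)\big).
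\end{equation}
Away from $\Lambda^c$ this says that the kinks are $t$-separated. Removing kinks preserves $\Omega_t$.

Draw $\sigma_0$ from $\mu_\Lambda$ and let $t$ increase. Whenever a gap has $|g|=t\leqslant\dist(g,\Lambda^c)$, erase its two kinks. The merged gap is longer than $t$, so this defines a process $\sigma_t\in\Omega_t$.

To reverse this process, identify $x\in\R$ with the dipole $[x,x+t]$. We call $x$ \emph{admissible} for $\sigma$ at scale $t$ if it contains no kink, lies at distance at least $t$ from $\Lambda^c$, and the gaps created on either side of it satisfy \eqref{eq:hardcore}. The following properties are immediate.
\begin{itemize}
\item An admissible dipole is $t$-free, and admissibility depends only on the obstacles within distance $2t$ of the dipole.
\item Let $a$ be $t$-free. A dipole admissible for $\sigma^a$ is admissible for $\sigma$, and the converse holds if the dipole is at distance at least $t$ from $\partial a$.
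\item For a $t$-free pair, a dipole admissible for $\sigma^a$ and for $\sigma^b$ is admissible for $\sigma^{ab}$.
\end{itemize}

For every $\sigma$ with kinks in $\Lambda$, define $W_t(\sigma)$ by the linear equation
\begin{equation}\label{eq:linear}
\partial_te^{-W_t(\sigma)}=\int_{x\text{ admissible}}e^{-W_t(\sigma^x)}\,\dd x,\qquad W_0=N\log(2/\Delta)+\alpha\En .
\end{equation}
Its Dyson series converges. Indeed, $\En$ is bounded for fixed $\Lambda$, and the histories with $n$ insertions have measure at most $(t|\Lambda|)^n/n!$. For the same reason $W_t-N\log(2/\Delta)$ is bounded and Lipschitz in $(t,\alpha)$, uniformly in $\sigma$, as long as $\Lambda$ and $t$ stay in bounded sets. We write
\[
F_t(a,\sigma)=\delta_aW_t(\sigma),\qquad Q_t(a,b;\sigma)=\delta_a\delta_bW_t(\sigma).
\]
We set $w_t(x,\sigma)=e^{-F_t(x,\sigma)}$ if $x$ is admissible, and $w_t(x,\sigma)=0$ otherwise. Then \eqref{eq:linear} becomes the flow equation
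\begin{equation}\label{eq:flow}
\partial_tW_t(\sigma)=-\int w_t(x,\sigma)\,\dd x .
\end{equation}

\begin{lemma}\label{lem:forward}
The law of $\sigma_t$ is proportional to $e^{-W_t}1_{\Omega_t}\dd\sigma$. Given $\sigma_t$, the process $(\sigma_s)_{s\leqslant t}$, read with $s$ decreasing, is Markov and inserts the dipole $[x,x+s]$ at rate $w_s(x,\sigma_s)\,\dd x\,\dd s$.
\end{lemma}

\begin{proof}
Consider the map from $\sigma_0$ to $\sigma_t$ together with the list of erased dipoles. Up to null sets, it is a volume-preserving bijection onto the set of the following data: a configuration in $\Omega_t$, and a list of dipoles with decreasing lengths $t>s_1>s_2>\cdots$, each admissible once the previous ones have been inserted. Integrating $e^{-W_0}$ over the lists gives the Dyson series for $e^{-W_t}$. Integrating only over the dipoles shorter than $s$ gives the stated rates.
\end{proof}

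\subsection{The backward equation}

We call the process of Lemma~\ref{lem:forward} the \emph{forward process}. It can be started from any configuration. More generally, let $\hat\E$ refer to the process started from $\sigma$ at scale $t$ with some bounded rates $\hat w_s\geqslant0$. Dynkin's formula gives
\begin{equation}\label{eq:backward}
\partial_sG_s=\int\hat w_s\,\delta_xG_s\,\dd x+H_s
\quad\Longrightarrow\quad
G_t(\sigma)=\hat\E\Big[G_0(\sigma_0)+\int_0^tH_s(\sigma_s)\,\dd s\Big].
\end{equation}
In particular, $G_t(\sigma)=\E[G_0(\sigma_0)\mid\sigma_t=\sigma]$ solves this equation with $\hat w=w$ and $H=0$. Apply $\delta_a$ to that equation, for a $t$-free interval $a$, and use \eqref{eq:backward} again. This yields
\begin{equation}\label{eq:response}
\delta_aG_t(\sigma)=\E^a\Big[\delta_aG_0(\sigma_0)+\int_0^t\!\!\int\big(w_s(x,\sigma^a_s)-w_s(x,\sigma_s)\big)\delta_xG_s(\sigma_s)\,\dd x\,\dd s\Big],
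\end{equation}
where under $\E^a$ the process starts from $\sigma$ and has rates $w_s(x,\sigma_s^a)$.

\section{Analysis of the flow equation}

We now establish \eqref{eq:ansatz} at all scales where dipoles are rare. To quantify this, let
\[
Y_t^2=\sup_{s\leqslant t}\ \sup_{\Lambda,\sigma,x}\ (s/t)^{1/4}s^2w_s(x,\sigma),\qquad
S_t=\sup_{s\leqslant t}Y_s^2+\int_0^tY_s^2\frac{\dd s}{s}.
\]
By construction $Y_s^2\leqslant(t/s)^{1/4}Y_t^2$ for $s\leqslant t$, so that
\begin{equation}\label{eq:dominated}
\int_0^tY_s^2\,(s/t)^{1/2}\frac{\dd s}{s}\lesssim Y_t^2 .
\end{equation}
We say that $t$ is \emph{controlled} if $S_t\leqslant\eps_0$, where $\eps_0$ is a sufficiently small absolute constant.

\begin{remark}\label{rem:continuity}
Several estimates below are proved by assuming them up to scale $t$ and improving the constant. To justify this, restrict $\Lambda$ to a fixed bounded set. Then $W_t$ is uniformly Lipschitz in $t$, the class of $t$-free intervals shrinks as $t$ grows, and the comparison functions are bounded below once $t\geqslant t_0>0$. On $[0,1]$ we propagate Proposition~\ref{prop:apriori} and Lemma~\ref{lem:extension} together, with the dipoles shorter than $t_0$ suppressed, and then let $t_0\to0$. No constant depends on $t_0$ or on the bounded set.
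\end{remark}

\subsection{Estimates on the force}

\begin{proposition}\label{prop:apriori}
Let $t$ be controlled.
\begin{enumerate}[a)]
\item \textbf{\textup{(Second differences)}} For every $t$-free pair, $|Q_t(a,b;\sigma)|\leqslant5\Phi(a,b)$.
\item \textbf{\textup{(Locality)}} Let $a$ be $t$-free for $(\Lambda,\sigma)$ and for $(\Lambda',\sigma')$. Suppose that their kinks, and also the sets $\Lambda$ and $\Lambda'$, coincide within distance $d\geqslant10^{-3}|a|$ of $\partial a$. Then
\[
|F_t^\Lambda(a,\sigma)-F_t^{\Lambda'}(a,\sigma')|\lesssim|a|/d .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
a) Assume the bound with $6$ in place of $5$ for $s\leqslant t$. Write $w,w^a,w^b,w^{ab}$ for the rates of $x$ in $\sigma,\sigma^a,\sigma^b,\sigma^{ab}$. If $w>0$, then either $w^a=we^{-Q_s(a,x;\sigma)}$, or $w^a=0$ and the dipole is within distance $s$ of $\partial a$. In both cases
\begin{equation}\label{eq:ratediff}
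|w^a-w|\lesssim w\,s\,\Phi_a^s(x)\leqslant Y_s^2s^{-1}\Phi^s_a(x).
\end{equation}
If $x$ is admissible for $\sigma^{ab}$, then $w^{ab}=(w^aw^b/w)e^{-D}$, where
\[
D=\delta_xQ_s(a,b;\sigma)=Q_s(a,x;\sigma^b)-Q_s(a,x;\sigma)=O(s\Phi_a^s(x)).
\]
For such $x$ let $\hat w=(w^aw^b/w)(1-e^{-D})/D$, which is positive. For all other $x$ let $\hat w=0$; then $w^{ab}=0$, and one of $w^a,w^b$ vanishes. Applying $\delta_a\delta_b$ to \eqref{eq:flow} gives the exact equation
\[
\partial_sQ_s=\int\hat w\,\delta_xQ_s\,\dd x-\int_{w>0}\frac{(w^a-w)(w^b-w)}{w}\,\dd x .
\]
By \eqref{eq:ratediff} and Lemma~\ref{lem:kernel}, the last term is
\[
O\Big(Y_s^2\int\Phi_a^s\Phi_b^s\Big)=O\big(Y_s^2s^{-1}(s/t)^{1/2}\Phi(a,b)\big).
\]
Hence \eqref{eq:backward} and \eqref{eq:dominated} give
\begin{equation}\label{eq:Qrep}
Q_t(a,b;\sigma)=\alpha\,\hat\E\big[\delta_a\delta_b\En(\sigma_0)\big]+O\big(Y_t^2\Phi(a,b)\big).
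\end{equation}
By \eqref{eq:bare}, this improves the constant to $2\alpha+C\eps_0\leqslant5$. We note for later use that
\begin{equation}\label{eq:hatw}
|\hat w-w|\lesssim Y_s^2s^{-2}\min\big(1,s/\dist(x,\partial a\cup\partial b)\big).
\end{equation}

b) Assume the bound with a constant $K$ for $s\leqslant t$. Let $J$ be the $d$-neighbourhood of $\partial a$, let $d_x=\dist(x,J^c)$, and let $D_s(\sigma,\sigma')$ be the difference of the two forces. The products $\sigma(p)\sigma(q)$ and $\sigma'(p)\sigma'(q)$ agree when $p$ and $q$ lie in the same component of $J$. Therefore $|D_0|\lesssim|a|/d$.

With primes referring to $(\Lambda',\sigma')$, we have
\[
\partial_sD_s=\int\big[(w-w^a)-(w'-w'^a)\big]\,\dd x .
\]
If $d_x<3s$, we bound both brackets by \eqref{eq:ratediff}. If $d_x\geqslant3s$, admissibility is the same in the two systems, and $|w-w'|\lesssim KY_s^2s^{-2}\,s/d_x$ by assumption. When such an $x$ is admissible for $\sigma$ but not for $\sigma^a$, the integrand is $w-w'$, and $s\Phi_a^s(x)\asymp1$. When it is admissible for $\sigma^a$, the integrand is
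\[
(w-w')(1-e^{-Q})+w'(e^{-Q'}-e^{-Q}),\qquad Q=Q_s(a,x;\sigma).
\]
The second term is a positive multiple of $Q-Q'=D_s(\sigma^x,\sigma'^x)-D_s(\sigma,\sigma')$. It is thus the generator of a process which inserts the same dipoles in both systems, and this preserves their agreement on $J$. The remaining terms are bounded by
\[
C(1+K)\frac{Y_s^2}{s}\int\Phi_a^s(x)\min(1,s/d_x)\,\dd x\lesssim(1+K)\frac{Y_s^2}{s}\frac{|a|}{d},
\]
as one sees by treating $d_x\geqslant d/2$ and $d_x<d/2$ separately. Now \eqref{eq:backward} gives $|D_t|\leqslant C(1+(1+K)\eps_0)|a|/d$, which improves the constant if $K$ is a large absolute number.
\end{proof}

By part b), the limit
\[
F_t(r)=\lim_{L\to\infty}F_t^{[-L,L]}([p,p+r],\vac)
\]
exists and does not depend on $p$. We define the running fugacity $y_t$ by
\[
y_t^2=t^2e^{-F_t(t)} .
\]
Part b) also shows that $t^2w_t\lesssim y_t^2$ and that
\begin{equation}\label{eq:ratevac}
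\big|w_t(x,\sigma)-y_t^2/t^2\big|\lesssim Y_t^2t^{-2}\min\big(1,t/\dist(x,\text{obstacles})\big).
\end{equation}
From \eqref{eq:flow} and \eqref{eq:ratediff}, for an $s$-free interval $a$,
\begin{equation}\label{eq:dF}
|\partial_sF_s(a,\sigma)|\lesssim Y_s^2s^{-1}\log(4|a|/s).
\end{equation}

The force can be recovered from the second differences. The configuration with kinks at $0,r,r+\rho,r+2\rho$ is obtained from $\vac$ by flipping $a=[0,r]$ and $b=[r+\rho,r+2\rho]$. It is also obtained by flipping $a'=[0,r+2\rho]$ and $b'=[r,r+\rho]$. Computing its potential in both ways gives, for $r,\rho\geqslant t$,
\begin{equation}\label{eq:identity}
F_t(r+2\rho)-F_t(r)=\lim_{L\to\infty}\big[Q_t(a,b;\vac)-Q_t(a',b';\vac)\big].
\end{equation}
Any two lengths in $[t,1000t]$ can be compared with a third, larger one by this identity. Thus Proposition~\ref{prop:apriori} shows that, in any environment,
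\begin{equation}\label{eq:anyflip}
e^{-F_t(a,\sigma)}\asymp y_t^2/t^2\qquad\text{if $a$ is $t$-free and }t\leqslant|a|\leqslant1000t .
\end{equation}

\begin{lemma}\label{lem:extension}
The scale $1$ is controlled, and $Y_t\lesssim\Delta t$ for $t\leqslant1$. If $T\geqslant1$ and $S_T\leqslant\eps_0/C$ for a large absolute $C$, then $9T$ is controlled and $Y_t\lesssim Y_T$ on $[T,9T]$.
\end{lemma}

\begin{proof}
For $|a|\leqslant1$ we have $F_0(a,\sigma)=2\log(2/\Delta)+O(1)$. For a $T$-free interval with $|a|\in[T,9T]$ we have $e^{-F_T(a,\sigma)}\lesssim Y_T^2/T^2$ by \eqref{eq:anyflip}. In either case, as long as the scales remain controlled, \eqref{eq:dF} shows that the force changes by $O(\eps_0)$ up to scale $|a|$. This gives the bounds on $Y_t$. These bounds in turn keep $S_t$ below $\eps_0/2$, and we conclude by Remark~\ref{rem:continuity}.
\end{proof}

\subsection{The running magnetisation}

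To evaluate the expectation in \eqref{eq:Qrep}, we show that the magnetisation of a block hardly depends on its environment.

Let $P\subset\R$ have at most ten points in each interval of length $t$ at distance at least $2t$ from $\Lambda^c$. Consider a process $(\tau_s)_{s\leqslant t}$ which starts from $\vac$ and inserts $s$-free dipoles of length $s$. We call it \emph{$P$-close} if its rates differ from $w_s(x,\tau_s)$ by
\[
O\big(Y_s^2s^{-2}\min(1,s/\dist(x,P))\big).
\]
Proposition~\ref{prop:apriori}b) provides the main example. If $(\sigma_s)$ is the forward process started from $\sigma\in\Omega_t$, then $\tau_s=\sigma\sigma_s$ is $P$-close, with $P$ the set of kinks of $\sigma$. By \eqref{eq:hatw} the same is true of the process in \eqref{eq:Qrep}, once $\partial a\cup\partial b$ is added to $P$.

\begin{lemma}\label{lem:magn}
For controlled $t$ there is $M_t\in[1/2,1]$ with the following property. Let $J$ be an interval of length at most $2t$ at distance $D$ from $\Lambda^c$, and let $|f|\leqslant1_J$. For every $P$-close process,
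\begin{equation}\label{eq:block}
\Big|\E\!\int\! f\tau_0-M_t\!\int\! f\Big|\lesssim t\Big(Y_t^2+\frac tD\Big),\qquad
\Var\Big(\int\! f\tau_0\Big)\lesssim t^2\Big(Y_t^2+\frac tD\Big).
\end{equation}
Moreover $M_0=1$ and, almost everywhere,
\begin{equation}\label{eq:dM}
t\,\partial_tM_t=-2y_t^2\big(M_t+O(Y_t^2)\big).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $D\geqslant10t$. Let $G_s(\tau)$ be the expectation of $\int f\tau_0$ under the forward process in a large box $\Lambda'\supset\Lambda$, started from $\tau$ at scale $s$. Put $f_*(x)=(1+\dist(x,J)^2/t^2)^{-1}$.

For an $s$-free interval $a=[x,x+s]$ and $s'\leqslant s\leqslant t$, we have $\int\Phi_a^{s'}f_*\lesssim f_*(x)\log(4s/s')$. Suppose that $|\delta_{x'}G_{s'}|\leqslant Ks'f_*(x')$ at all scales $s'\leqslant s$. Then \eqref{eq:response}, \eqref{eq:ratediff} and \eqref{eq:dominated} give
\begin{equation}\label{eq:deltaG}
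\delta_aG_s(\tau)=-2\,\E^a\!\int_af\tau_0+O\big(KY_s^2\,sf_*(x)\big).
\end{equation}
The first term is $O(sf_*(x))$, so the supposition holds with an absolute $K$.

Along a $P$-close process, $G_s(\tau_s)$ is the sum of a martingale and a drift. The predictable quadratic variation of the martingale is at most
\[
C\int_0^t\!\!\int Y_s^2f_*^2\,\dd x\,\dd s\lesssim t^2Y_t^2 .
\]
We compare the rates in $\Lambda$ and in $\Lambda'$ by Proposition~\ref{prop:apriori}b). The drift is then bounded pathwise by
\[
C\int_0^t\frac{Y_s^2}{s}\int\min\Big(1,\frac{s}{\dist(x,P\cup\Lambda^c)}\Big)f_*(x)\,\dd x\,\dd s
\lesssim\int_0^t\frac{Y_s^2}{s}\Big(s\log\frac{4t}{s}+\frac{t^2}{D}\Big)\dd s
\lesssim tY_t^2+\frac{t^2}{D}.
\]
This proves \eqref{eq:block} with $G_t(\vac)$ in place of $M_t\int f$.

For the forward process in $\Lambda$ and $P=\emptyset$, the drift is only $O(t^2/D)$. Hence $G_t(\vac)$ converges as $\Lambda'\uparrow\R$. The limit is linear in $f$, translation invariant and bounded by $\int|f|$, so it has the form $M_t\int f$. A given point is covered by a dipole with probability $O(S_t)$, and therefore $M_t\geqslant1/2$.

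Finally, take $f=1_{[0,T]}$ and $t\in[T/2,T]$. We have $\partial_tG_t(\vac)=\int w_t(x,\vac)\,\delta_xG_t(\vac)\,\dd x$. The process under $\E^a$ in \eqref{eq:deltaG} is $\partial a$-close. By \eqref{eq:block}, in the limit $\Lambda'\uparrow\R$,
\[
\delta_xG_t(\vac)=-2M_t\int_x^{x+t}f+O\big(Y_t^2tf_*(x)\big),\qquad w_t(x,\vac)=y_t^2/t^2 .
\]
Integration over $x$ and $t$, with dominated convergence, gives \eqref{eq:dM}.
\end{proof}

\subsection{The remainder}

We can now make \eqref{eq:ansatz} precise. Let $\kappa_t=\alpha M_t^2$.

\begin{proposition}\label{prop:remainder}
Let $t$ be controlled and $\sigma\in\Omega_t$. Let $(a,b)$ be a $t$-free pair as in \eqref{eq:bare}, with $|b|\lesssim t$ and $D=\dist(b,\Lambda^c)$. Then
\begin{equation}\label{eq:remainder}
\big|Q_t(a,b;\sigma)-\kappa_t\,\delta_a\delta_b\En(\sigma)\big|\lesssim Y_t^2\,\Phi(a,b)+t/D .
\end{equation}
Moreover, if $t\leqslant r\leqslant9t$ and $r$ is controlled, then
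\begin{equation}\label{eq:yflow}
\log\frac{y_r}{r}-\log\frac{y_t}{t}=-\kappa_t\log\frac{1+r}{1+t}+O\Big(\sup_{t\leqslant s\leqslant r}Y_s^2\Big).
\end{equation}
\end{proposition}

\begin{proof}
We insert \eqref{eq:bare} in \eqref{eq:Qrep} and write $\sigma_0=\sigma\tau_0$. Cut $b$ and $B$ into intervals with lengths in $[t/2,t]$. The pieces of $B$ at distance more than $D/2$ from $b$ contribute $O(t/D)$.

Let $J\subset b$ and $J'\subset B$ be two of the other pieces. They are at distance at least $t/2$ from each other. On $J\times J'$ the formula
\[
k(p-q)=\int_0^\infty\omega e^{-\omega(1+|p-q|)}\,\dd\omega
\]
writes $k$ as a superposition of products $f(p)g(q)$ with $|f|,|g|\leqslant1$, of total weight $k(\dist(J,J'))$. By \eqref{eq:block} and the Cauchy--Schwarz inequality,
\[
\hat\E\Big[\int_Jf\sigma\tau_0\int_{J'}g\sigma\tau_0\Big]
=M_t^2\int_Jf\sigma\int_{J'}g\sigma+O\big(t^2(Y_t^2+t/D)\big).
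\]
The sum of $t^2k(\dist(J,J'))$ over all pieces is $O(\Phi(a,b))$, and $\Phi(a,b)\lesssim1$. This proves \eqref{eq:remainder}.

The identity \eqref{eq:identity} also holds for $\En$ in place of $W_t$. Combining it with \eqref{eq:remainder}, we obtain
\[
F_t(r)-F_t(t)=2\kappa_t\log\frac{1+r}{1+t}+O(Y_t^2).
\]
By \eqref{eq:dF}, we may replace $F_t(r)$ by $F_r(r)$ within the error stated in \eqref{eq:yflow}.
\end{proof}

\section{The running couplings}

In this section we turn \eqref{eq:dM} and \eqref{eq:yflow} into a perturbation of \eqref{eq:KT}, and we classify its trajectories. Fix $A\geqslant3$ and a small absolute constant $\eps_1\ll\eps_0$. We assume from now on that $|\alpha-1|\leqslant A\Delta$, and that $\Delta$ is small in terms of $A$ and $\eps_1$.

Let $l=\log(1+t)$. At integer $l\geqslant1$ put $\eta(l)=2y_t(1+t)/t$. Put $\eta(0)=\Delta$, and interpolate $\log\eta$ linearly between the integers. Define
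\[
\xi(l)=\kappa_t-1+\eta(l)^2e^{-l},\qquad \varrho=|\xi|+\eta .
\]
Let $l_*$ be the first time at which $\varrho=\eps_1$, with $l_*=\infty$ if there is none, and let $t_*=e^{l_*}-1$.

\begin{proposition}\label{prop:ode}
All finite scales $t\leqslant9t_*$ are controlled. For $l\leqslant l_*$ we have $Y_t\asymp y_t$ and $2y_t(1+t)/t=\eta(1+O(\eta^2))$, and almost everywhere
\begin{equation}\label{eq:ode}
\xi'=-\eta^2\big(1+O(\varrho)\big),\qquad(\log\eta)'=-\xi+O(\eta^2).
\end{equation}
The initial values are $\xi(0)=\alpha-1+\Delta^2$ and $\eta(0)=\Delta$. The exit time $l_*$ is lower semicontinuous in $\alpha$, and $(\xi,\eta)(l)$ is continuous in $\alpha$ on $\{l\leqslant l_*\}$.
\end{proposition}

\begin{proof}
Since $\kappa_t\leqslant1+1/20$, equation \eqref{eq:yflow} shows that $y_s\lesssim(t/s)^{1/8}y_t$ for controlled $s\leqslant t$. Together with $s^2w_s\lesssim y_s^2$, this gives $Y_t\asymp y_t$.

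As $t\to0$ we have $y_t/t\to\Delta/2$, and the errors in \eqref{eq:yflow} sum to $O(\Delta^2)$ over the dyadic scales below $1$. Over one unit of $l$, the coupling $\kappa$ changes by $O(\eta^2)$. Hence \eqref{eq:yflow} gives the formula for $y_t$ and the second equation in \eqref{eq:ode}. By \eqref{eq:dM},
\[
\frac{\dd\kappa}{\dd l}=-\kappa\eta^2(1-e^{-l})\big(1+O(\eta^2)\big).
\]
The term $\eta^2e^{-l}$ in $\xi$ cancels the factor $1-e^{-l}$, and we obtain the first equation.

This equation gives $\int_0^l\eta^2\lesssim\xi(0)-\xi(l)\lesssim\eps_1$ for $l\leqslant l_*$, and so $S_t\lesssim\eps_1$. Lemma~\ref{lem:extension} therefore extends the controlled range by induction.

On the set of $\alpha$ for which $t$ is controlled, $y_t$ and $M_t$ are uniform limits of continuous finite-volume quantities, since the errors are $O(t/L)$. Running the same induction for nearby values of $\alpha$ gives the last assertions.
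\end{proof}

We note that $l_*\gtrsim1/(A\Delta)$, because $\varrho'=O(\varrho^2)$. Let
\[
\zeta=\xi/\eta,\qquad I=\xi^2-\eta^2,\qquad\lambda=\lambda(l)=l+1/\Delta .
\]
From \eqref{eq:ode},
\begin{equation}\label{eq:derived}
\zeta'=\eta\big(\zeta^2-1+O(\varrho)\big),\qquad(1/\eta)'=\zeta+O(\eta),\qquad|I'|\lesssim\varrho^2|\xi'| .
\end{equation}

\begin{lemma}\label{lem:cones}
Let $l\leqslant l_*$.
\begin{enumerate}[a)]
\item If $\zeta(l)\in[-2,-1/2]$, then $\eta$ increases on $[l,l_*]$ and $l_*\leqslant l+C/\eta(l)$. If $\varrho(l)\geqslant\eps_1/2$, then $|\zeta(l)+1|\leqslant1/4$.
\item If $l_*=\infty$, then $\eta\to0$ and $\xi\downarrow\xi_\infty\geqslant0$.
\item If $\zeta(l)\geqslant2$, then $l_*=\infty$ and $\xi_\infty^2=I(l)+O(\xi(l)^3)>0$.
\item If $l_*=\infty$ and $\xi_\infty=0$, then $\alpha=1+\Delta+O(\Delta^2)$, $\zeta=1+O(\eta)$ and $|\log(\lambda\eta)|\lesssim\lambda^{-1/2}$.
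\end{enumerate}
\end{lemma}

\begin{proof}
a) By \eqref{eq:derived}, $\zeta$ cannot leave $[-2,-1/2]$, and in this range $(1/\eta)'\leqslant-1/4$. For the second claim, $|I|\lesssim A^2\Delta^2+\eps_1^3\ll\eps_1^2$, so $|\xi|$ is close to $\eta$. Since $\xi\leqslant\xi(0)\ll\eps_1$, the sign of $\xi$ is negative.

b) The function $\xi$ is decreasing and bounded, so $\int\eta^2<\infty$. As $\log\eta$ is Lipschitz, $\eta\to0$. If $\xi_\infty<0$, then $\eta$ would eventually grow.

c) The condition $\zeta\geqslant2$ persists, and so $\varrho\leqslant\frac32\xi(l)<\eps_1$ from then on. The total variation of $I$ after time $l$ is $O(\xi(l)^3)$, while $I(l)\geqslant\frac34\xi(l)^2$.

d) Here $\xi\geqslant0$, so $(\log\eta)'\lesssim\eta^2$ and $\sup_{l'\geqslant l}\varrho(l')\lesssim\varrho(l)$. Since $I(\infty)=0$, we obtain $|I(l)|\lesssim\varrho(l)^3$, that is $\zeta=1+O(\eta)$. At $l=0$ this is the claim about $\alpha$. Finally, $(1/\eta)'=1+O(\eta)$ integrates to $1/\eta=\lambda+O(\log\lambda)$.
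\end{proof}

\section{Recovering the two phases}

We now relate the trajectories to $m$ and $\chi$. When $l_*=\infty$, the forward process describes all scales.

\begin{proposition}\label{prop:order}
If $l_*=\infty$, then $m=\lim_{t\to\infty}M_t>0$, so that $\alpha m^2=1+\xi_\infty$. Moreover,
\begin{equation}\label{eq:smeared}
\Big\langle\Big(\frac1t\int_0^t\sigma\Big)^2\Big\rangle=M_t^2+O\Big(\sup_{s\geqslant t}Y_s^2\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Lambda=[-L,L]$, and let $J\subset[-L/2,L/2]$ be an interval of length $t$. By Lemmas~\ref{lem:forward} and~\ref{lem:magn},
\[
\E\Big[\Big(\frac1t\int_J\sigma_0\Big)^2\,\Big|\,\sigma_t\Big]
=M_t^2\Big(\frac1t\int_J\sigma_t\Big)^2+O(Y_t^2+t/L).
\]
This gives the upper bound in \eqref{eq:smeared}.

The configuration $\sigma_L\in\Omega_L$ has $O(1)$ kinks in $[-L/2,L/2]$. The dipoles inserted between the scales $L$ and $t$ put $O(t\int_t^LY_s^2s^{-2}\dd s)$ kinks in $J$ on average. Thus, averaged over the position of $J$, the probability that $\sigma_t$ has a kink in $J$ is $O(\sup_{s\geqslant t}Y_s^2+t/L)$. By the Griffiths inequalities, the second moment for each $J$ is at most the second moment in a box of radius $L/4$ centred at $J$. Letting $L\to\infty$ gives the lower bound. By mixing, the left-hand side of \eqref{eq:smeared} tends to $m^2$.
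\end{proof}

When $l_*<\infty$, the flow gives no direct information beyond $t_*$. We reach the larger scales by comparison with models which have a larger $\alpha$ and leave the controlled range later.

\begin{proposition}\label{prop:disorder}
If $l_*<\infty$, then $m=0$ and $\log\chi=l_*+O(\log l_*)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: lower bound.} Away from the boundary, the kinks of $\sigma_{t_*}$ are $t_*$-separated. The forward process changes a given spin with probability $O(\eps_1)$. Averaging over translations as in the previous proof, we find that $\langle\sigma(0)\sigma(p)\rangle\geqslant1/2$ for $|p|\leqslant t_*/100$. Hence $\chi\geqslant t_*/100$.

\textbf{Step 2: annuli.} Let $b_R$ be the expectation of $\sigma(0)$ for $\Lambda=\{R\leqslant|p|\leqslant10R\}$. In this measure the whole interval $(-R,R)$ carries a single spin. We claim that
\begin{equation}\label{eq:annulus}
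b_R\leqslant1-c\qquad\text{for all }R\geqslant100t_* .
\end{equation}

Put $t=R/100$. By Lemma~\ref{lem:cones}, $\alpha<1+3\Delta$ and $t_*(1+3\Delta)=\infty$. Let $\alpha'$ be the supremum of those $\beta\in[\alpha,1+3\Delta]$ for which $t_*(\beta)\leqslant t$. By semicontinuity, $t_*(\alpha')\leqslant t$. Choose $\alpha''>\alpha'$ close to $\alpha'$. Then $t_*(\alpha'')>t$, and the trajectory of $\alpha''$ has $\varrho\geqslant\eps_1/2$ at time $l_*(\alpha')$. By Lemma~\ref{lem:cones}a), $y_t(\alpha'')\gtrsim\eps_1$. Since $b_R$ increases with $\alpha$, it suffices to prove \eqref{eq:annulus} for $\alpha''$.

No erased dipole meets $(-R,R)$, so $\sigma_0(0)=\sigma_t(0)$. Consider the two windows $J_\pm=\pm[4R,5R]$. Erasing a gap of length between $t$ and $3t$ in a window maps $\Omega_t$ to itself. By Lemma~\ref{lem:forward} and \eqref{eq:anyflip}, the expected number of such gaps in $\sigma_t$ is therefore $O(y_t^2)$. Hence, with probability at least $1/2$, each window contains a set of measure at least $t$ whose points are at distance at least $t$ from all kinks.

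Flip an interval $[u,v]$ with $u\in J_-$ and $v\in J_+$ chosen in these sets. This reverses $\sigma_t(0)$, preserves $\Omega_t$, and multiplies the weight by at least $cy_t^2/t^2$, again by \eqref{eq:anyflip}. Each resulting configuration has a bounded number of kinks in the windows, and so it arises in a bounded number of ways. Integrating over $(u,v)$ gives
\[
\mathbb P(\sigma_t(0)=-1)\gtrsim y_t^2\big(\mathbb P(\sigma_t(0)=1)-1/2\big),
\]
which proves \eqref{eq:annulus}.

\textbf{Step 3: power-law decay.} Let $m_R$ be the expectation of $\sigma(0)$ for $\Lambda=[-R,R]$. We show that for $K\geqslant2$,
\begin{equation}\label{eq:recursion}
m_{10KR}\leqslant b_{KR}\,m_R+\frac{C}{KR}\int_0^Rm_p\,\dd p .
\end{equation}
It suffices to argue on the lattice, where $m_{10KR}$ is the probability that $0$ is connected to the exterior of $[-10KR,10KR]$ in the wired random-cluster model. Take a self-avoiding open path from $0$ to the exterior, and let $pq$ be its last edge leaving $[-R,R]$.

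Suppose first that $|q|\leqslant KR$. Then $0$ is connected to the complement of $[-R,R]$. This event has probability at most $m_R$, and it depends only on the edges touching $[-R,R]$. In addition, $[-KR,KR]$ is connected to the exterior by the other edges. By comparison of boundary conditions, this has conditional probability at most $b_{KR}$.

Suppose next that $|q|>KR$. Then $pq$ is open, and $0$ is connected to $p$ without using it. This has probability at most $CJ_{pq}\,m_{|p|}$. Summing over $p$ and $q$, and letting $h\to0$, gives \eqref{eq:recursion}.

Let $c$ be the constant in \eqref{eq:annulus}. Choose $K$ with $2C/K\leqslant c/2$, and then $\nu\in(0,1/2)$ with $(10K)^\nu(1-c/2)\leqslant1$. Induction on \eqref{eq:recursion} gives $m_R\leqslant(R/1000t_*)^{-\nu}$. In particular, $m=0$.

\textbf{Step 4: upper bound.} For $S=[-R,R]$, the Griffiths inequalities give $\langle\sigma_0\sigma_p\rangle_S^{\mathrm{free}}\leqslant m_{|p|}$ on the lattice. As $h\to0$, the sum $\sum_{p\in S,\,q\notin S}\tanh(J_{pq})\langle\sigma_0\sigma_p\rangle^{\mathrm{free}}_S$ is thus at most
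\[
Cm_R+C\int_0^R\frac{m_p\,\dd p}{1+R-p}\lesssim(R/t_*)^{-\nu}\log R .
\]
For $R=t_*l_*^{2/\nu}$ this is less than $1/2$, because $l_*$ is large. We sum \eqref{eq:SL} over $z$ in a finite volume with free boundary conditions, and take the maximum over the base point. This gives $\chi\leqslant4R$.
\end{proof}

\section{Dependence on the coupling}

The errors in \eqref{eq:ode} do not vanish as $\alpha\to\alpha_c$, so that system alone cannot give the critical exponent. We need to know how fast nearby trajectories separate. For this we study
\[
u_t(a,\sigma)=\partial_\alpha F_t(a,\sigma).
\]
Since $\partial_\alpha W_t(\sigma)=\E[\En(\sigma_0)\mid\sigma_t=\sigma]$, the backward equation \eqref{eq:response} applies with $G_0=\En$. We compare $u_t$ with the solution of the linearised scaling equations along the curve $\eta=1/\lambda$, namely
\[
U(l)=\frac23\Big(\Delta\lambda^2-\frac1{\Delta^2\lambda}\Big).
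\]
This function solves $U''=2U/\lambda^2$ with $U(0)=0$ and $U'(0)=2$. Equivalently,
\begin{equation}\label{eq:volterra}
U=2l+\mathcal KU,\qquad\mathcal Kf(l):=\int_0^l\frac{2(l-l')}{\lambda'^2}f(l')\,\dd l',\qquad\lambda':=\lambda(l').
\end{equation}

\begin{proposition}\label{prop:derivative}
For every absolute $C_1$ there is an absolute $\theta_0>0$ with the following property. Let $|\alpha-1|\leqslant3\Delta$, $\epsilon\geqslant0$ and $l_1\leqslant l_*$, with $\epsilon\lambda(l_1)^2\leqslant\theta_0$. Suppose that
\begin{equation}\label{eq:hyp}
|\log(\lambda\eta)|\leqslant C_1\lambda^{-1/2}+\epsilon\lambda^2\qquad\text{on }[0,l_1].
\end{equation}
Then for $l\leqslant l_1$, all $\Lambda$, all $\sigma\in\Omega_t$ and all admissible dipoles $a$ at scale $t$,
\begin{equation}\label{eq:derivative}
|u_t(a,\sigma)-U(l)|\lesssim\Delta\lambda^2\big(\sqrt\Delta+\epsilon\lambda^2\big).
\end{equation}
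\end{proposition}

\begin{proof}
For $1\leqslant s\leqslant t$ and $l'=\log(1+s)$, the hypothesis gives $Y_s\asymp1/\lambda'$. It also gives $|\kappa_s-1|\lesssim\lambda'^{-1/2}+\epsilon\lambda'^2$, by integrating \eqref{eq:ode} over a unit interval. Under $\E^a$, a given spin of $\sigma_s$ differs from that of $\sigma$ with probability $O(1/\lambda')$. A given spin of $\sigma_0$ does so with probability $O(\Delta)$. The inserted kinks of $\sigma_s$ have density $O(\lambda'^{-2}/s)$.

\textbf{Step 1: the initial term.} The configuration $\sigma$ is constant within distance $t/2$ of $a$, and the points further away contribute $O(1)$ to $\delta_a\En$. Therefore
\[
\E^a[\delta_a\En(\sigma_0)]=2l+O(1+\Delta l).
\]

\textbf{Step 2: the kernel.} For $1\leqslant s\leqslant t$, let
\[
\mathcal R=\{x:2s\leqslant\dist(x,\partial a)\leqslant t/8\},\qquad
K_s(x)=2\kappa_sy_s^2s^{-1}\Phi_a(x)1_{\mathcal R}(x).
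\]
Write $w=w_s(x,\sigma_s)$ and $w^a=w_s(x,\sigma_s^a)$. We claim that
\begin{equation}\label{eq:kernelerror}
\E^a\int|w^a-w-K_s(x)|\,\dd x\lesssim\frac{1+\lambda'^{-1/2}\log(t/s)}{s\lambda'^2}.
\end{equation}
Outside $\mathcal R$ this follows from \eqref{eq:ratediff}, since $\int_{\mathcal R^c}\Phi_a^s\lesssim1$.

A point $x\in\mathcal R$ fails to be admissible with probability $O(\lambda'^{-2})$. If it is admissible, then
\[
w^a-w=w\big(-Q_s(a,x;\sigma_s)+O(s^2\Phi_a(x)^2)\big).
\]
We make three replacements in this formula.
\begin{itemize}
\item We replace $w$ by $y_s^2/s^2$. By \eqref{eq:ratevac} and the density of the inserted kinks, the expected relative error is $O(s/t+\lambda'^{-2}\log\lambda')$.
\item We replace $Q_s$ by $\kappa_s\delta_a\delta_x\En(\sigma_s)$. Since $\sigma_s\in\Omega_s$, the error is $O(\lambda'^{-2}s\Phi_a(x)+s/t)$ by \eqref{eq:remainder}.
\item We replace $\delta_a\delta_x\En(\sigma_s)$ by $-2s\Phi_a(x)$. By \eqref{eq:bare}, the expected error is $O(\lambda'^{-1}s\Phi_a(x)+s/t+s^2\Phi_a(x)^2)$. The three terms come from the inserted dipoles, from the kinks of $\sigma$, and from replacing $k$ by the inverse square at the point $x$.
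\end{itemize}
We have $\int_{\mathcal R}\Phi_a=4\log(t/s)+O(1)$ and $\int_{\mathcal R}(s/t+s^2\Phi_a^2)\lesssim s$. This proves \eqref{eq:kernelerror}.

We now pass to the variable $l'$ and use that $4y_s^2=\eta(l')^2(1+O(e^{-l'}+\eta^2))$. The integrals $\E^a\int(w^a-w)\,\dd x\,\dd s$ and $\E^a\int|w^a-w|\,\dd x\,\dd s$ then both have density
\begin{equation}\label{eq:density}
\frac{2(l-l')}{\lambda'^2}+O\Big(\frac{1+(l-l')(\lambda'^{-1/2}+\epsilon\lambda'^2+e^{-l'})}{\lambda'^2}\Big)
\end{equation}
with respect to $\dd l'$. The same holds for $s\leqslant1$, where \eqref{eq:ratediff} and $Y_s\lesssim\Delta s$ show that everything fits in the error term.

\textbf{Step 3: the remainder.} Let $e(l)$ be the supremum of the left-hand side of \eqref{eq:derivative}, with $\Lambda$ restricted to a fixed bounded set so that it is finite. Let $\mathcal N=1+\sup_{l\leqslant l_1}e(l)/(\Delta\lambda^2)$. In \eqref{eq:response}, write $u_s=U(l')+(u_s-U(l'))$, and subtract \eqref{eq:volterra}. Step 1 and \eqref{eq:density} give
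\[
e\leqslant g+\mathcal Ke,\qquad g(l)=C\mathcal N\Delta\big(\lambda^{3/2}+\epsilon\lambda^4\big).
\]
The operator $\mathcal K$ is positive. The equation $h''=2h/\lambda^2$ has the solutions $\lambda^2$ and $1/\lambda$, so the resolvent kernel of $\mathcal K$ is
\[
\frac{2}{3\lambda'^2}\Big(\frac{\lambda^2}{\lambda'}-\frac{\lambda'^2}{\lambda}\Big)\leqslant\frac{\lambda^2}{\lambda'^3}.
\]
It follows that
\[
e(l)\leqslant g(l)+\lambda^2\int_0^l\frac{g(l')}{\lambda'^3}\,\dd l'\lesssim\mathcal N\Delta\lambda^2\big(\sqrt\Delta+\epsilon\lambda^2\big).
\]
For small $\Delta$ and $\theta_0$ this forces $\mathcal N\leqslant2$, and \eqref{eq:derivative} follows.
\end{proof}

\section{Critical behaviour}

It remains to combine the preceding sections. We use repeatedly that \eqref{eq:KT} is invariant under
\[
(\xi,\eta)(l)\mapsto\delta^{-1}(\xi,\eta)(l/\delta),
\]
and that the errors in \eqref{eq:ode} vanish under this rescaling as $\delta\to0$. Along a solution of \eqref{eq:KT}, the quantity $I$ is constant and
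\begin{equation}\label{eq:explicit}
(1/\eta)'=\zeta,\qquad(1/\eta)''=I/\eta .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:kondo}]
Take $A=\max(3,|\gamma|)$ and $\delta=\Delta$. The rescaled trajectory converges to the solution of \eqref{eq:KT} started from $(\gamma,1)$, locally uniformly before its blow-up time. By \eqref{eq:explicit}, this time is $T(\gamma)$, and $\zeta\to-1$ as it is approached. Lemma~\ref{lem:cones}a) then gives $\Delta l_*\to T(\gamma)$. We conclude by Proposition~\ref{prop:disorder}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1: the critical point.} Take $A=3$. By Propositions~\ref{prop:order} and~\ref{prop:disorder}, the three conditions $l_*<\infty$, $m=0$ and $\chi<\infty$ are equivalent in this range. By Lemma~\ref{lem:cones}, they hold for $\alpha=1-\Delta$ and fail for $\alpha=1+3\Delta$. So $\alpha_c$ lies between these two values, and by monotonicity $\chi<\infty$ for all $\alpha<\alpha_c$.

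We have $l_*<\infty$ if and only if $\zeta$ enters $(-2,-1/2)$ before $l_*$. We have $l_*=\infty$ and $\xi_\infty>0$ if and only if $\zeta$ enters $(2,\infty)$. Both conditions are open in $\alpha$, by Proposition~\ref{prop:ode}. Since $m$ is monotone, neither can hold at $\alpha_c$. Therefore $l_*=\infty$ and $\xi_\infty=0$ at $\alpha_c$.

Lemma~\ref{lem:cones}d) now gives $\alpha_c=1+\Delta+O(\Delta^2)$ and $\xi(l)=(1+o(1))/l$. Part a) follows from Proposition~\ref{prop:order}, because $M_t^2=m^2(1+\xi+O(\eta^2))$ and $\sup_{s\geqslant t}Y_s^2=O(l^{-2})$.

\textbf{Step 2: separation of trajectories.} Let $\epsilon=\Delta|\alpha-\alpha_c|$, and let $C_1$ be twice the implicit constant in the last bound of Lemma~\ref{lem:cones}d). Recall that $\log y_t=\log t-\frac12F_t(t)$. We integrate \eqref{eq:derivative} in the coupling, and then let $\Lambda\uparrow\R$. For $\epsilon\lambda^2\leqslant\theta_0$ this gives
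\begin{equation}\label{eq:separation}
\log\frac{\eta(l;\alpha)}{\eta(l;\alpha_c)}
=-\frac{\alpha-\alpha_c}{2}\Big(U(l)+O\big(\Delta\lambda^2(\sqrt\Delta+\epsilon\lambda^2)\big)\Big)+O(\lambda^{-2}),
\end{equation}
provided that \eqref{eq:hyp} holds at each intermediate coupling $\beta$, with $\epsilon$ replaced by $\Delta|\beta-\alpha_c|$.

This proviso holds with strict inequality at $\beta=\alpha_c$. Since $U/2\leqslant\Delta\lambda^2/3$, the conclusion \eqref{eq:separation} returns it with strict inequality, after decreasing $\theta_0$ if necessary. The proviso also keeps $\varrho=O(\Delta)$, so the trajectories do not exit. By continuity in $\beta$, \eqref{eq:separation} holds unconditionally.

\textbf{Step 3: the scaling limit.} Let $\alpha\to\alpha_c$ from one side, and write $\pm$ for the sign of $\alpha-\alpha_c$. Rescale with $\delta=\sqrt\epsilon$, and denote the rescaled time by $v=\sqrt\epsilon\,l$. On compact subsets of $(0,\sqrt{\theta_0})$, the rescaled $\eta$ is bounded above and below by \eqref{eq:separation}. The rescaled $\xi$ is then bounded by \eqref{eq:ode}. Along subsequences we thus obtain a solution $(\bar\xi,\bar\eta)$ of \eqref{eq:KT} which satisfies
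\[
\log\big(v\bar\eta(v)\big)=\mp\frac{v^2}{3}\big(1+O(\sqrt\Delta+v^2)\big).
\]
By \eqref{eq:explicit} and the behaviour at $v=0$, we must have $1/\bar\eta=\sinh(\sqrt{\bar I}\,v)/\sqrt{\bar I}$, where $\bar I=\bar\xi^2-\bar\eta^2$. Comparing the terms of order $v^2$ gives
\[
\bar I=\pm2\big(1+O(\sqrt\Delta)\big).
\]
By continuous dependence, the convergence extends locally uniformly to the whole interval of existence of this solution.

If $\alpha<\alpha_c$, then $\bar\eta$ blows up at $v=\pi/\sqrt{|\bar I|}$, and $\bar\xi/\bar\eta\to-1$ there. By Lemma~\ref{lem:cones}a), $\sqrt\epsilon\,l_*\to\pi/\sqrt{|\bar I|}$. Proposition~\ref{prop:disorder} gives part b).

If $\alpha>\alpha_c$, then $\bar\xi/\bar\eta=\cosh(\sqrt{\bar I}\,v)$ exceeds $2$ at a finite time. By Lemma~\ref{lem:cones}c), $\xi_\infty/\sqrt\epsilon\to\sqrt{\bar I}$. Proposition~\ref{prop:order} gives part c).
\end{proof}

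\appendix

\section{A kernel estimate}

The following estimate was used in Proposition~\ref{prop:apriori}. It expresses that the interaction between two flips, mediated by a dipole of length $s$, is small once $s$ is small compared with their separation.

\begin{lemma}\label{lem:kernel}
Let $a,b$ be disjoint or nested intervals whose four endpoints are at mutual distance at least $t/2$. For $s\leqslant t$,
\[
s\int\Phi_a^s\Phi_b^s\,\dd x\lesssim(s/t)^{1/2}\,\Phi(a,b).
\]
\end{lemma}

\begin{proof}
We split $\R$ according to the nearest endpoint. By symmetry, it suffices to treat the region where this is a given $u\in\partial a$. Let $d\geqslant t/2$ be the distance from $u$ to the closest other endpoint.

In this region $|x-p|\geqslant\max(|u-p|/2,|x-u|)$ for each of the three other endpoints $p$. Hence
\[
\Phi_a^s(x)\Phi_b^s(x)\lesssim\Phi_b(u)\,\frac{\min(1/s,1/|x-u|)}{1+|x-u|/d},
\]
and the integral over the region is $O(\Phi_b(u)\log(4d/s))$.

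The number $\Phi(a,b)$ is the integral of $\Phi_b$ over a set which contains an interval of length $d/2$ adjacent to $u$. On that interval $\Phi_b\asymp\Phi_b(u)$, and so $d\,\Phi_b(u)\lesssim\Phi(a,b)$. The claim follows because $(s/d)\log(4d/s)\lesssim(s/t)^{1/2}$.
\end{proof}

\end{document}
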